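\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1:}\par\smallskip}
\newcommand{\eop}{\hfill$\Box$\medskip}

\title{\bf Real-Analytic Non-Integrability of the $N$-Body Problem for Arbitrary Masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract:} With the help of Kronecker's approximation theorem, we show that the Newtonian $N$-body problem has no complete system of real-analytic first integrals in involution, for every $N\geq3$, all positive masses and every dimension $d\geq2$. In fact, any complete system of commuting $C^\infty$ integrals is dependent to infinite order at each collinear central configuration at rest. No mass is assumed to be small, and the integrals need only be defined on the real phase space. In the plane we show that there is not even one real-analytic integral independent of the energy and the angular momentum. This last statement is proved for all masses if $N=3$, and for all masses outside a proper analytic subset if $N\geq4$.\\

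{\bf AMS Subject Classification} 11J71, 34M35, 37J30, 70F10, 70F15, 70H07.

\section{Introduction}

In 1887, Bruns \cite{Bruns} showed that the three-body problem has no algebraic first integrals beyond the classical ones; see \cite{JT} for a complete proof and for general $N$. Soon afterwards Poincar\'e \cite{Poincare} excluded further analytic integrals. His integrals, however, must depend analytically on a small mass parameter, so his theorem says nothing about any particular choice of masses. This left the following question (see \cite{Kozlov} for background): {\it given $N\geq3$ fixed positive masses, can the Newtonian $N$-body problem be integrated by first integrals which are real-analytic on its real phase space?}

One line of work replaces the real phase space by the complex one. Using the theories of Ziglin \cite{Z1} and of Morales-Ruiz and Ramis \cite{MR}, Tsygvintsev \cite{Ts} and Boucher and Weil \cite{BW} proved that the planar three-body problem is not meromorphically integrable. Morales-Ruiz and Simon \cite{MS} treated further cases, and Maciejewski, Przybylska and Combot \cite{MPC} treated the planar problem with any number of bodies. These theorems concern integrals which are meromorphic near a complex solution curve, and a real-analytic function need not extend that far. Ziglin \cite{Z2} showed, for some other mechanical systems, that monodromy can also exclude real-analytic integrals when the relevant loops approach the real phase space in a family of orbits. Our use of a degenerating family is related to this observation.

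A second line of work constructs real chaotic motions, following Moser \cite{Moser}. For the restricted three-body problem see Xia \cite{Xia} and Guardia, Mart\'in and Seara \cite{GMS}. For the full planar three-body problem see Moeckel \cite{Moeckel}, and Guardia, Mart\'in, Paradela and Seara \cite{GMPS}, who obtained a horseshoe whenever the masses are not all equal. For $N\geq4$ and arbitrary masses we know of no earlier answer to the question above.

We answer it in the negative for all $N\geq 3$ and all masses. One step borrows a lemma from an argument of Yu and Zhang \cite{YZ}, who proved that the potential cannot stay constant along a non-rigid motion of elliptical type. They expand it in harmonics, bring finitely many phases back together by Kronecker's theorem, and use the positivity of the masses to find a coefficient which does not vanish. Here the constant quantity is an arbitrary first integral, and the elliptical motions are the homographic ones. As their angular momentum tends to zero, the linearized period map oscillates in the logarithm of the angular momentum, whereas the Taylor series of an integral cannot do so. Kronecker's theorem separates the harmonics, so that each imposes its own condition on the integral. The positivity of the masses then shows that there are too many conditions.

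Let $\mathcal X_d=\{q\in(\R^d)^N:\sum m_iq_i=0\}$, with $d\geq2$, and let $\mathcal C_d$ be the set of collisions. The phase space $\mathcal P=(\mathcal X_d\setminus\mathcal C_d)\times\mathcal X_d$ is a connected open subset of the symplectic vector space $V=\mathcal X_d\times\mathcal X_d$ of dimension $2n$, where $n=d(N-1)$. Newton's equations
\begin{equation}\label{newton}
\ddot q_i=-\sum_{j\neq i}m_j\frac{q_i-q_j}{|q_i-q_j|^3}
\end{equation}
form the Hamiltonian system of
\begin{equation}
H=\frac12\sum_im_i|\dot q_i|^2-\sum_{i<j}\frac{m_im_j}{|q_i-q_j|}.
\end{equation}
We denote its flow by $\phi^t$. A {\it first integral} is a function on $\mathcal P$ which is constant along solutions. For $d=2$ we write $J=\sum m_i\,q_i\wedge\dot q_i$ for the angular momentum.\\

{\bf Definition.} A {\it normalized collinear central configuration} is a vector $a\in\R^N$ with distinct entries such that
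\begin{equation}\label{cc}
\sum_{j\neq i}m_j\frac{a_i-a_j}{|a_i-a_j|^3}=a_i,\qquad 1\leq i\leq N.
\end{equation}

There is exactly one for each ordering of the bodies (Moulton \cite{Moulton}). The collinear central configurations in $\mathcal X_d$ are obtained from these by rotation and scaling.\\

{\bf Section 2} sets up the variational equations along the elliptical homographic motions. The theorems are stated in {\bf Section 3}. {\bf Section 4} contains the lemmas, from which the theorems are deduced in {\bf Section 5}.

\section{The Variational Equations of the Elliptical Homographic Motions}

Fix $a$ as in (\ref{cc}), and put
\begin{equation}
(\mathsf Ay)_i=\sum_{j\neq i}m_j\frac{y_i-y_j}{|a_i-a_j|^3},\qquad y\in\R^N.
\end{equation}
This operator is symmetric for the inner product $\sum m_iy_iy_i'$. Since the masses are positive, it is positive definite on $\mathcal X_1=\{y:\sum m_iy_i=0\}$. Let $\kappa_1,\ldots,\kappa_{N-1}$ be its eigenvalues on $\mathcal X_1$, where $\kappa_1=1$ belongs to the eigenvector $a$.

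These eigenvalues are not all equal to $1$. Otherwise the off-diagonal entries of $\mathsf A$ would give $|a_i-a_j|^3=\sum m_l$ for all $i\neq j$, which is impossible for three points on a line. Thus
\begin{equation}\label{kappa}
\kappa_k>0\ \mbox{ for all }k,\qquad \kappa_k\neq1\ \mbox{ for some }k.
\end{equation}
We set
\begin{equation}
\mu_k=\sqrt{9+16\kappa_k},\qquad \nu_k=\sqrt{9-8\kappa_k},
\end{equation}
where $\nu_k$ may be imaginary.

Identify $\R^d$ with $\C\times\R^{d-2}$. For real $\sigma$ with $0<|\sigma|\leq1$, consider the solution of $\ddot z=-z/|z|^3$ with period $2\pi$, eccentricity $e=(1-\sigma^2)/(1+\sigma^2)$ and angular momentum $2\sigma/(1+\sigma^2)$. In terms of $x=\tan(u/2)$, where $u$ is the eccentric anomaly, it is
\begin{equation}\label{kepler}
z=\frac{2(x-i\sigma)^2}{(1+\sigma^2)(1+x^2)},\quad r=|z|=\frac{2(x^2+\sigma^2)}{(1+\sigma^2)(1+x^2)},\quad \frac{dt}{dx}=\frac{2r}{1+x^2}.
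\end{equation}
Then $q=z(t)a$ is a $2\pi$-periodic solution of (\ref{newton}). Its apocentre $x=\infty$ is the point
\begin{equation}
p(\sigma)=\Big(\frac{2a}{1+\sigma^2},\ i\sigma a\Big)\in\mathcal P.
\end{equation}
The curve $p(\sigma)$ is analytic through $\sigma=0$, although the orbit of $p(0)$ ends in total collision. Our object of study is
\begin{equation}
M(\sigma)=d\phi^{2\pi}(p(\sigma))\in Sp(V),\qquad \sigma\neq0.
\end{equation}

The following reduction is classical; see \cite{MeyerSchmidt}, and see \cite{MSS} for the limit $e\to1$ in the context of linear stability. In an orthonormal eigenbasis of $\mathsf A$, the variational equation splits into the $N-1$ {\it modes}
\begin{equation}
\ddot w=-\frac{\kappa}{r^3}\Big(w-3\frac{(w\cdot z)z}{r^2}\Big),\qquad w\in\R^d,\quad \kappa=\kappa_k.
\end{equation}
Write $w=(z(\xi+i\eta),\,r\chi)$ with $\chi\in\R^{d-2}$, and put
\[
\theta=(1+\sigma^2)r^2\frac d{dt}=(x^2+\sigma^2)\frac d{dx},\qquad g=(1+\sigma^2)^2r.
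\]
The mode becomes
\begin{equation}\label{second}
\begin{aligned}
\theta^2\xi-4\sigma\theta\eta&=(1+2\kappa)g\,\xi,\\
\theta^2\eta+4\sigma\theta\xi&=(1-\kappa)g\,\eta,\\
\theta^2\chi+4\sigma^2\chi&=(1-\kappa)g\,\chi.
\end{aligned}
\end{equation}
With $Y=(\xi,\eta,\chi)$ and $Z=\theta Y$ this reads
\begin{equation}\label{fuchs}
\frac{dY}{dx}=\frac{Z}{x^2+\sigma^2},\qquad
\frac{dZ}{dx}=\frac{4\sigma\mathsf SZ-4\sigma^2\mathsf EY}{x^2+\sigma^2}+\frac{2(1+\sigma^2)}{1+x^2}\mathsf DY,
\end{equation}
where $\mathsf SY=(\eta,-\xi,0)$, $\mathsf EY=(0,0,\chi)$ and $\mathsf DY=((1+2\kappa)\xi,(1-\kappa)\eta,(1-\kappa)\chi)$. For $d=2$, two solutions $(Y,Z)$ and $(Y',Z')$ have the constant symplectic product
\begin{equation}\label{form}
Y\cdot Z'-Z\cdot Y'-4\sigma\,Y\cdot\mathsf SY'.
\end{equation}

We now take all modes together and allow $x$ and $\sigma$ to be complex, with $|\sigma|$ small. The only singular points of (\ref{fuchs}) are $\pm i\sigma$ and $\pm i$; the point $x=\infty$ is regular. At $x=\infty$ we have
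\[
w=\frac{2Y}{1+\sigma^2},\qquad \dot w=\frac Z2-\sigma\mathsf SY,
\]
which is a holomorphic invertible change of variables near $\sigma=0$. By the {\it transport} along a path we mean the solution operator of (\ref{fuchs}) along it. We shall use the following transports.

\begin{itemize}
\item $O_-(\sigma)$ goes from $-\infty$ to $-\frac12$, and $O_+(\sigma)$ from $\frac12$ to $+\infty$, along the real axis. Both include the change of variables at $\infty$.
\item $\Delta_\pm(\sigma)$ goes once counterclockwise around $|x|=\frac12$, starting at $\pm\frac12$. We write $\Delta=\Delta_-$.
\item $L(\sigma)$ goes from $-\frac12$ to $\frac12$ along the upper half of this circle.
\item For $\sigma=\varrho e^{i\varphi}$, with $\varrho\neq0$ and $\varphi$ real, $T(\varrho,\varphi)$ goes from $-\frac12$ along the circle through the angle $\varphi$, then along the diameter to $\frac12e^{i\varphi}$, and then along the circle through the angle $-\varphi$ to $\frac12$.
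\end{itemize}

The matrices $O_\pm,\Delta_\pm,L$ are holomorphic and invertible near $\sigma=0$. The last path avoids $\pm i\sigma$. So for each sign of $\varrho$, the matrix $T$ is a holomorphic function on the universal cover of a punctured disc. By construction,
\begin{equation}\label{twist}
M(\sigma)=O_+T(\sigma,0)O_-\quad(\sigma\mbox{ real}),\qquad
T(\varrho,\varphi+2\pi)=\Delta_+^{-1}T(\varrho,\varphi)\Delta_-.
\end{equation}

\section{Main Results}

\begin{theorem}\label{smooth}
Let $N\geq3$, $d\geq2$, and let the masses be arbitrary positive numbers. Let $F_1,\ldots,F_n$, $n=d(N-1)$, be $C^\infty$ first integrals with $\{F_i,F_j\}=0$ for all $i,j$. Then $dF_1\wedge\cdots\wedge dF_n$ vanishes to infinite order at $(q,0)$ for every collinear central configuration $q$.
\end{theorem}

\begin{corollary}\label{analytic}
For all $N\geq3$, $d\geq2$ and all positive masses, the Newtonian $N$-body problem is not Liouville integrable by real-analytic first integrals.
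\end{corollary}

{\bf Remark.} The proof uses the integrals only near the point $(q,0)$ and near periodic orbits of the same negative energy. Hence the corollary remains true for integrals defined merely on a layer $\{h_1<H<h_2\}$ with $h_1<h_2\leq0$, however thin.\\

Call $a$ {\it non-resonant} if the $2(N-2)$ numbers
\begin{equation}\label{nonres}
\cos\pi\mu_k,\quad\cos\pi\nu_k\qquad(2\leq k\leq N-1)
\end{equation}
are pairwise distinct and different from $-1$.

\begin{theorem}\label{single}
Let $d=2$ and $N\geq 3$, and suppose that the masses have a non-resonant collinear central configuration. Then every real-analytic first integral $F$ satisfies $dF\wedge dH\wedge dJ\equiv0$.
\end{theorem}

\begin{theorem}\label{masses}
The hypothesis of Theorem \ref{single} holds for all positive masses if $N=3$. If $N\geq4$, it holds for all positive masses outside the zero set of a real-analytic function which is not identically zero.
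\end{theorem}

{\bf Remark.} For the planar three-body problem this is Poincar\'e's conclusion for each fixed choice of masses, equal masses included. We do not prove the conclusion of Theorem \ref{single} for the exceptional masses when $N\geq4$, nor its analogue for $d\geq3$. Theorem \ref{smooth} and Corollary \ref{analytic} have no exceptions.

\section{Some Lemmas}

We begin with the consequence of Kronecker's theorem which is used in \cite[Lemma 4.2]{YZ}.

\begin{lemma}\label{kron}
For any real $\omega_1,\ldots,\omega_s$ there are integers $n_j\to+\infty$ such that $e^{in_j\omega_l}\to1$ for every $l=1,\ldots,s$.
\end{lemma}

\begin{lemma}\label{separate}
Suppose that a finite sum $\sum c_{\lambda,l}\,\sigma^\lambda(\log\sigma)^l$, taken over distinct pairs $(\lambda,l)\in\C\times\Z_{\geq0}$, is $O(\sigma^K)$ as $\sigma\to0^+$. Then $c_{\lambda,l}=0$ whenever $\operatorname{Re}\lambda<K$.
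\end{lemma}

\pf{Lemma \ref{separate}}
Suppose not. Among the nonzero terms let $\alpha<K$ be the least real part of an exponent, and let $l$ be the highest power of the logarithm occurring with this real part. Divide by $\sigma^\alpha(\log\sigma)^l$ and put $s=-\log\sigma$. We find that
\[
\tau(s)=\sum_\omega c_{\alpha+i\omega,\,l}\,e^{-i\omega s}\longrightarrow0\qquad(s\to+\infty).
\]
By Lemma \ref{kron}, $\tau(s)=\lim_j\tau(s+n_j)=0$ for every $s$. So all the coefficients of $\tau$ vanish, a contradiction.\eop

Call a scalar or matrix function $f$ on an interval $(0,\sigma_0)$ {\it admissible} if it is an absolutely convergent sum
\begin{equation}\label{adm}
f(\sigma)=\sum_{\lambda\in\Lambda}\sum_{l\geq0}\sigma^\lambda(\log\sigma)^lf_{\lambda,l}(\sigma)
\end{equation}
with the following three properties:
\begin{itemize}
\item $\Lambda\subset\C$ is finite, and its elements are distinct modulo $\Z$;
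\item the $f_{\lambda,l}$ are holomorphic in a common punctured disc and meromorphic at $0$;
\item the absolute values of the terms with $l\geq l_0$ add up to $O(\sigma^{K(l_0)})$, where $K(l_0)$ is real and $K(l_0)\to+\infty$ as $l_0\to\infty$.
\end{itemize}
Sums and products of admissible functions are admissible, since integer powers of $\sigma$ can be absorbed in the coefficients.

\begin{lemma}\label{structure}
{\rm(i)} For each $j$ there is $K$ such that the derivatives of order $j$ of $\phi^{2\pi}$ at $p(\sigma)$ are $O(|\sigma|^{-K})$ as $\sigma\to0$.

{\rm(ii)} The functions $M(\sigma)$ and $M(-\sigma)$, $\sigma>0$, are admissible.
\end{lemma}

\pf{Lemma \ref{structure}}
On the diameter $x=e^{i\varphi}y$, $|y|\leq\frac12$, we have $|x^2+\sigma^2|=b^2$, where $b=(y^2+\varrho^2)^{1/2}$. By (\ref{fuchs}), the vector $X=(Y,Z/b)$ satisfies $|dX/dy|\leq K|X|/b$. Since $\int dy/b=O(\log(1/|\varrho|))$, Gronwall's inequality shows that the transport between any two points of the diameter is bounded by a power of $1/|\sigma|$.

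For real $\sigma$, the transports along the two real half-lines $|x|\geq\frac12$ are uniformly bounded. Also $r\geq\sigma^2$ on the orbit. So the change of variables from $(w,\dot w)$ to $(Y,Z)$, its inverse, and each derivative of the Newtonian vector field along the orbit are bounded by powers of $1/|\sigma|$. The variational equation of order $j$ is the first variational equation with a forcing term which is polynomial in the variations of lower order. Variation of constants and induction on $j$ give (i).

For (ii), choose matrices $R_\pm(\sigma)$, holomorphic near $0$, with $e^{2\pi iR_\pm}=\Delta_\pm$. By (\ref{twist}), the function $T_*=\sigma^{R_+}T\sigma^{-R_-}$, defined for $\varrho>0$, is single-valued. By the estimate above it grows at most like a power of $1/|\sigma|$, so it is meromorphic at $0$. Thus
\begin{equation}
M(\sigma)=O_+\,\sigma^{-R_+}\,T_*\,\sigma^{R_-}\,O_-,\qquad\sigma>0.
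\end{equation}

It remains to see that $\sigma^{R(\sigma)}$ is admissible when $R$ is holomorphic. For each eigenvalue $\lambda$ of $R(0)$, let $\Pi_\lambda(\sigma)$ be the spectral projection of $R(\sigma)$ for the eigenvalues near $\lambda$. It is holomorphic, and
\[
\sigma^{R}=\sum_\lambda\sum_{l\geq0}\sigma^\lambda\frac{(\log\sigma)^l}{l!}(R-\lambda)^l\Pi_\lambda.
\]
The matrix $(R-\lambda)\Pi_\lambda$ is nilpotent at $\sigma=0$. Hence $\|(R-\lambda)^l\Pi_\lambda\|\leq K^{l+1}|\sigma|^{\lfloor l/2n\rfloor}$, which gives the required bound on the tails. The proof for $M(-\sigma)$ is the same, with $\varrho<0$.\eop

Let $\mathcal K$ be the field of germs of meromorphic functions at $\sigma=0$, and let $\widehat{\mathcal K}=\C((\sigma))$. Let $\mathcal I_m$ be the $\mathcal K$-vector space of homogeneous polynomials $Q(\sigma,v)$ of degree $m$ in $v\in V$, with coefficients in $\mathcal K$, such that
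\begin{equation}\label{inv}
Q(\sigma,M(\sigma)v)=Q(\sigma,v)\qquad\mbox{for all small real }\sigma\neq0.
\end{equation}

A {\it family of integrals} is a $C^\infty$ function $G$ on $\R\times\mathcal P$ such that each $G(\sigma,\cdot)$ is a first integral. Let $\widehat G\in\R[[\sigma,v]]$ be the Taylor series of $G(\sigma,p(\sigma)+v)$ at the origin. We regard it as a series in $v$ over $\R((\sigma))$. If it is nonzero, its homogeneous part of lowest degree in $v$ is called its {\it initial form}. The next lemma is the central step.

\begin{lemma}\label{initial}
If the initial form $P$ of a family of integrals has degree $m$, then $P$ is a $\widehat{\mathcal K}$-linear combination of elements of $\mathcal I_m$.
\end{lemma}

\pf{Lemma \ref{initial}}
Let $G_j(\sigma,v)$ be the term of degree $j$ in the Taylor expansion of $G(\sigma,p(\sigma)+v)$ in $v$. It is smooth in $\sigma$, and it is $O(|\sigma|^\infty)$ for $j<m$. For $\sigma\neq0$, compare the terms of degree $m$ in
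\[
G(\sigma,\phi^{2\pi}(p(\sigma)+v))=G(\sigma,p(\sigma)+v).
\]
By Lemma \ref{structure}(i), the contributions of the $G_j$ with $j<m$ are $O(|\sigma|^\infty)$. Therefore
\begin{equation}\label{flat}
G_m(\sigma,M(\sigma)v)-G_m(\sigma,v)=O(|\sigma|^\infty).
\end{equation}

For $\sigma>0$, let $f(\sigma)$ be the linear operator $Q\mapsto Q\circ M(\sigma)-Q$ on homogeneous polynomials of degree $m$. By Lemma \ref{structure}(ii) it has an expansion (\ref{adm}), and (\ref{flat}) says that $fG_m=O(\sigma^\infty)$.

Given $K$, we may cut off the sum over $l$ at any sufficiently high level, and replace each remaining $f_{\lambda,l}G_m$ by a truncation of the Laurent series $f_{\lambda,l}P$, with total error $O(\sigma^K)$. The exponents $\lambda+j$, with $\lambda\in\Lambda$ and $j\in\Z$, are distinct. So Lemma \ref{separate} applies, and letting $K\to\infty$ gives
\begin{equation}\label{each}
f_{\lambda,l}P=0\qquad\mbox{for all }\lambda,l.
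\end{equation}
Negative values of $\sigma$ give a second system of the same kind.

Together these are linear equations in finitely many unknowns, with coefficients in $\mathcal K$. Their solutions over $\widehat{\mathcal K}$ are therefore spanned by their solutions over $\mathcal K$. By (\ref{adm}), a solution over $\mathcal K$ satisfies (\ref{inv}).\eop

For small $\sigma>0$ and $j\in\Z$, put
\[
T_j=T((-1)^j\sigma,j\pi),\qquad s_j=L^{-1}T_j.
\]
Each $s_j$ is the transport along a loop based at $-\frac12$. The loop of $s_0$ runs along the real diameter from left to right and returns along the upper semicircle. The loop of $s_1$ runs along the lower semicircle and returns along the diameter. They encircle $i\sigma$ and $-i\sigma$ respectively, and $s_0s_1=\Delta$. By (\ref{twist}) we have $s_{j+2}=\Delta^{-1}s_j\Delta$. It follows that
\begin{equation}\label{braid}
s_js_{j+1}=\Delta\qquad\mbox{for all }j.
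\end{equation}
Let $\mathcal G_\sigma$ be the Zariski closure of the group generated by $s_0$ and $s_1$, and put
\[
\Gamma_\sigma=O_-^{-1}[\mathcal G_\sigma,\mathcal G_\sigma]\,O_-.
\]
The standard facts on algebraic groups used below can be found in \cite{Borel}.

\begin{lemma}\label{group}
For small $\sigma>0$, the group $\Gamma_\sigma$ is a connected non-solvable subgroup of $Sp(V\otimes\C)$. If $Q\in\mathcal I_m$, then $Q(\sigma,\cdot)$ is $\Gamma_\sigma$-invariant for all sufficiently small $\sigma>0$.
\end{lemma}

\pf{Lemma \ref{group}}
The matrices $M_j=O_+T_jO_-$ are the values at $\sigma$ of analytic continuations of $M$. The continuation starts on the positive axis if $j$ is even, and on the negative axis if $j$ is odd. Since $Q$ is single-valued, the identity theorem shows that each $M_j$ is symplectic and preserves $Q(\sigma,\cdot)$. The same then holds for
\[
M_j^{-1}M_l=O_-^{-1}s_j^{-1}s_lO_-.
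\]

Let $\mathcal N$ be the group generated by all $s_j^{-1}s_l$. By (\ref{braid}), $s_ls_j^{-1}=s_{l-1}^{-1}s_{j-1}$. So for any fixed $j$, both $\{s_j^{-1}s_l\}_l$ and $\{s_ls_j^{-1}\}_l$ generate $\mathcal N$. Conjugation by $s_j$ takes the first set to the second. Hence $\mathcal N$ is normal in $\langle s_0,s_1\rangle$. The quotient is cyclic, because $s_0$ and $s_1$ have the same image in it. Thus the Zariski closure of $\mathcal N$ contains $[\mathcal G_\sigma,\mathcal G_\sigma]$. This proves that $\Gamma_\sigma$ is symplectic and preserves $Q(\sigma,\cdot)$.

At $x=\pm i\sigma$, the system (\ref{fuchs}) has a simple pole with diagonalizable residue. The eigenvalues of the residue are $0,0,2,-2$ on each $(\xi,\eta)$-block, and $1,-1$ for each component of $\chi$. They are integers, so $s_0$ and $s_1$ are unipotent. Consequently $\mathcal G_\sigma$ is connected. If it were solvable, the Lie--Kolchin theorem would make $s_0$ and $s_1$ simultaneously triangular, and $\Delta=s_0s_1$ would be unipotent.

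However, $\Delta(\sigma)$ tends to $\Delta(0)$. At $\sigma=0$ the equations (\ref{second}) decouple and have a regular singular point at $x=0$. The exponents there are $(-1\pm\mu_k)/2$ for $\xi$ and $(-1\pm\nu_k)/2$ for $\eta$. So on the $(\xi,\eta)$-block of the $k$-th mode, $\Delta(0)$ has the eigenvalues
\begin{equation}\label{eig}
-e^{\pm i\pi\mu_k},\qquad-e^{\pm i\pi\nu_k}.
\end{equation}
The last two equal $1$ only if $\nu_k$ is an odd integer, which forces $\kappa_k=1$ or $\kappa_k\leq0$. By (\ref{kappa}), $\Delta(0)$ is not unipotent. Therefore $\mathcal G_\sigma$ is not solvable for small $\sigma$, and its commutator subgroup is connected and not solvable.\eop

For $d=2$, write $V=V_1\oplus V^\perp$. Here $V_1=\C a\times\C a$ is the first mode, of real dimension $4$, and $V^\perp$ is the sum of the other modes. We use the same letters for the complexifications of these real spaces.

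\begin{lemma}\label{noinv}
Let $d=2$ and let $a$ be non-resonant. Then each $Q\in\mathcal I_m$ depends only on the $V_1$-component of $v$.
\end{lemma}

\pf{Lemma \ref{noinv}}
Let $\sigma>0$ be small. The first mode is the variational equation of the Kepler problem. It is solved by differentiating the Kepler motion with respect to its four orbital elements. Since $t(x)$ is holomorphic for $|x|\leq\frac12$, (\ref{kepler}) shows that these solutions are meromorphic in that disc. So $\mathcal G_\sigma$ acts trivially on the first mode.

Let $W_1,W_2,\ldots$ be the composition factors of the other modes under $\mathcal G_\sigma$. The eigenvalues of $\Delta$ are close to those in (\ref{eig}), so by non-resonance none of them is $1$. As $s_0$ and $s_1$ are unipotent, no $W_i$ has dimension one. Each mode has dimension $4$, so $\dim W_i$ is $2$ or $4$. Non-resonance also says that the $2(N-2)$ reciprocal pairs in (\ref{eig}) are disjoint. Hence no two of the $W_i$ are isomorphic.

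We claim that the image of $\mathcal G_\sigma$ on $W_i$ is $Sp(W_i)$. In dimension $2$ the image is a connected irreducible subgroup of $SL_2$, so it is $SL_2$. In dimension $4$ it preserves (\ref{form}), so it is either $Sp_4$ or the third symmetric power of $SL_2$. In the latter group, every unipotent $s\neq1$ satisfies $(s-1)^3\neq0$.

On the other hand, let $R$ be the residue at $x_0=\pm i\sigma$ on the mode in question. The Poincar\'e--Dulac--Levelt normal form \cite[\S16]{IY} gives a fundamental matrix
\[
B(x)(x-x_0)^R(x-x_0)^{R'},
\]
where $B$ is holomorphic and invertible, and $R'$ maps each eigenspace of $R$ into the sum of the eigenspaces with larger eigenvalue. Since $R$ has only three distinct eigenvalues, $R'^3=0$. Thus $(s_0-1)^3=(s_1-1)^3=0$. As $s_0$ and $s_1$ are not both trivial on $W_i$, the symmetric power is excluded.

The image of $\mathcal G_\sigma$ in $\prod Sp(W_i)$ is reductive and topologically generated by unipotents, hence semisimple. On each $W_i$ exactly one of its simple factors acts, by the standard representation. One factor cannot act on two of the $W_i$, since they would then be isomorphic. So the image is the whole product.

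Take the derived group of a Levi subgroup of $\mathcal G_\sigma$. It lies in $[\mathcal G_\sigma,\mathcal G_\sigma]$, and it still maps onto $\prod Sp(W_i)$. Under this group, the sum of the modes $k\geq2$ is isomorphic to $\bigoplus W_i$, so it contains a dense orbit. Thus $\Gamma_\sigma$ fixes $V_1$ pointwise and has a dense orbit in $V^\perp$. The assertion now follows from Lemma \ref{group}.\eop

The next lemma is Ziglin's \cite{Z1}. We include the proof, because we need it over the field $\R((\sigma))$.

\begin{lemma}\label{ziglin}
Let $F_1,\ldots,F_s$ be $C^\infty$ first integrals, and suppose that $dF_1\wedge\cdots\wedge dF_s$ does not vanish to infinite order at $p(0)$. Then there are $s$ families of integrals, each a polynomial in $F_1,\ldots,F_s$ with coefficients depending smoothly on $\sigma$, whose initial forms are algebraically independent over $\R((\sigma))$.
\end{lemma}

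\pf{Lemma \ref{ziglin}}
Put $\Bbbk=\R((\sigma))$. Differentials and orders are taken with respect to $v$, with each $dv_j$ of order one. We write $h^\circ$ for the initial form of a series $h$. By hypothesis, $d\widehat F_1\wedge\cdots\wedge d\widehat F_s\neq0$.

Suppose that $h_1,\ldots,h_{i-1}\in\Bbbk[\widehat F_1,\ldots,\widehat F_{i-1}]$ have been found with independent initial forms. Consider the $h\in\Bbbk[\widehat F_1,\ldots,\widehat F_i]$ of positive order for which
\[
\Theta(h)=dh_1\wedge\cdots\wedge dh_{i-1}\wedge dh\neq0.
\]
One such $h$ is $\widehat F_i$ minus its constant term. Choose $h$ so as to minimize the nonnegative integer
\[
\delta(h)=\ord\Theta(h)-\ord h-\sum_{j<i}\ord h_j.
\]

Suppose that $h_1^\circ,\ldots,h_{i-1}^\circ,h^\circ$ are algebraically dependent. Take a weighted homogeneous relation $R$ between them, of least degree in the last variable, and let $D$ be its weight. Then $\partial_iR(h_1^\circ,\ldots,h^\circ)\neq0$. For $h'=R(h_1,\ldots,h_{i-1},h)$ we have
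\[
\ord h'>D,\qquad\Theta(h')=\partial_iR(h_1,\ldots,h_{i-1},h)\,\Theta(h)\neq0.
\]
Hence $\delta(h')=\delta(h)+D-\ord h'<\delta(h)$, a contradiction. So we may take $h_i=h$.

Finally, multiply each $h_i$ by a power of $\sigma$, so that its coefficients as a polynomial in the $\widehat F_j$ lie in $\R[[\sigma]]$. By Borel's lemma these coefficients are Taylor series of smooth functions.\eop

\section{The Proofs of Main Results}

\pf{Theorem \ref{smooth}}
By rotation and scaling we may assume that $(q,0)=p(0)$. Suppose that $dF_1\wedge\cdots\wedge dF_n$ does not vanish to infinite order there. Lemma \ref{ziglin} gives algebraically independent initial forms $P_1,\ldots,P_n$, of degrees at most $m$, say. The corresponding families commute, and the Poisson bracket in $v$ is homogeneous. Hence $\{P_i,P_j\}=0$.

Let $Q_1,\ldots,Q_s$ be a basis of $\mathcal I_0\oplus\cdots\oplus\mathcal I_m$ over $\mathcal K$. Let $\mathfrak a$ be the space of quadratic forms on $V$, with coefficients in $\mathcal K$, which Poisson-commute with all the $Q_i$. It is defined by linear equations over $\mathcal K$. So for small $\sigma\neq0$, a basis of $\mathfrak a$ specializes to a basis of the quadratic forms which commute with all the $Q_i(\sigma,\cdot)$.

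By Lemma \ref{group}, for small $\sigma>0$ these forms include the Hamiltonians of the Lie algebra of $\Gamma_\sigma$, which is not abelian. Therefore there are $f,f'\in\mathfrak a$ with
\begin{equation}\label{noncomm}
\{f,f'\}\neq0.
\end{equation}

By Lemma \ref{initial}, $f$ and $f'$ commute with $P_1,\ldots,P_n$. We now conclude as in \cite{MR}. Over the field $\widehat{\mathcal K}(v)$, the differentials $dP_1,\ldots,dP_n$ span an isotropic subspace of dimension $n$ in a symplectic space of dimension $2n$. This subspace is its own orthogonal complement, so it contains $df$ and $df'$. Hence $\{f,f'\}=0$, which contradicts (\ref{noncomm}).\eop

\pf{Corollary \ref{analytic}}
Let $F_1,\ldots,F_n$ be commuting real-analytic first integrals. By Theorem \ref{smooth}, the analytic form $dF_1\wedge\cdots\wedge dF_n$ vanishes to infinite order at a point. Since $\mathcal P$ is connected, it vanishes identically.\eop

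\pf{Theorem \ref{single}}
{\bf Step 1.} Assume that $F$ is invariant under rotations and that $dF\wedge dH\wedge dJ\not\equiv0$. By analyticity, this form does not vanish to infinite order at $p(0)$. Lemma \ref{ziglin} gives three rotation-invariant families of integrals with independent initial forms $P_1,P_2,P_3$. By Lemmas \ref{initial} and \ref{noinv}, these are polynomials on the four-dimensional space $V_1$.

The families are annihilated by the Hamiltonian vector fields $X_H$ and $X_J$. Taking the terms of lowest degree in $v$, we see that each $P_i$ is constant in the directions $X_H(p(\sigma))$ and $X_J(p(\sigma))$. These vectors lie in $V_1$. They are independent, because at $\sigma=0$ they equal $(0,-a/4)$ and $(2ia,0)$. So $P_1,P_2,P_3$ are polynomials in two variables, and cannot be independent. This proves the theorem for rotation-invariant integrals.

{\bf Step 2.} For a general $F$, consider the Fourier coefficients
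\[
F_l(q,\dot q)=\frac1{2\pi}\int_0^{2\pi}F(e^{i\vartheta}q,e^{i\vartheta}\dot q)\,e^{-il\vartheta}\,d\vartheta.
\]
They are complex-valued real-analytic first integrals. It suffices to prove that $F_l\equiv0$ for $l\neq0$. Suppose that $l\neq 0$ and $F_l\not\equiv0$.

The point $p(1)=(a,ia)$ lies on a circular orbit, so it is a critical point of $H-J$. The flow $\psi^t=e^{-it}\phi^t$ of $H-J$ fixes this point, and $F_l\circ\psi^t=e^{-ilt}F_l$. Let $P$, $Q$ and $\ell$ be the lowest homogeneous Taylor terms at $p(1)$ of
\[
F_l,\qquad H-J-(H-J)(p(1)),\qquad J-J(p(1)),
\]
respectively. The linearized flow preserves $Q$ and $\ell$, and multiplies $P$ by $e^{-ilt}$. In particular, $P$ is not constant.

The form $\ell$ is linear and vanishes on $V^\perp$. Non-resonance implies $\kappa_k\neq1$ for $k\geq2$. So by (\ref{second}) with $\sigma=1$, the linearized flow has no nonzero stationary solution in $V^\perp$. Hence $Q$ is a quadratic form which is nondegenerate on $V^\perp$. It follows that $Q$ and $\ell$ are algebraically independent. It also follows that every $Q-\beta\ell^2$, $\beta\in\C$, has rank at least $4$, and so is irreducible over $\C$.

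Step 1 applies to $|F_l|^2$. Taking lowest terms gives $d(P\bar P)\wedge dQ\wedge d\ell=0$. So there is a weighted homogeneous relation $R(P\bar P,Q,\ell)=0$, in which $R$ is not divisible by its first variable. Then $P$ divides the nonzero polynomial
\[
R(0,Q,\ell)=c\,\ell^{\,j}\prod_i(Q-\beta_i\ell^2).
\]
By unique factorization, $P$ is a constant times a product of some of these factors. Thus $P$ is preserved by the linearized flow. This contradicts $l\neq0$.\eop

\pf{Theorem \ref{masses}}
{\bf Step 1.} Let $N=3$. Order the bodies so that the middle one is the heaviest: $a_1<a_2<a_3$ and $m_2\geq m_1,m_3$. Put
\[
c=a_3-a_1,\qquad a_2-a_1=\alpha c,\qquad a_3-a_2=\beta c,
\]
so that $\alpha+\beta=1$. From (\ref{cc}) and $\kappa_2=\operatorname{tr}\mathsf A-1$ we obtain
\[
c^3=m_1+m_3+m_2\Big(\frac1{\alpha^{2}}+\frac1{\beta^{2}}\Big),\qquad
\kappa_2-1=\frac1{c^3}\Big(m_1\frac{1+\alpha+\alpha^2}{\alpha^2}+m_3\frac{1+\beta+\beta^2}{\beta^2}\Big).
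\]
Thus $\kappa_2>1$. The inequality $\kappa_2<\frac52$ is equivalent to
\[
m_1\frac{3-(1-\alpha)^2}{\alpha^2}+m_3\frac{3-(1-\beta)^2}{\beta^2}<3m_2\Big(\frac1{\alpha^2}+\frac1{\beta^2}\Big),
\]
which holds by our choice of ordering. So $5<\mu_2<7$, and $\cos\pi\mu_2\neq-1$.

If $\kappa_2>\frac98$, then $\cos\pi\nu_2>1$, and $a$ is non-resonant. If $\kappa_2\leq\frac98$, then $0\leq\nu_2<1$ and
\[
\mu_2-5=\frac{16(\kappa_2-1)}{\mu_2+5}<\frac{8(\kappa_2-1)}{1+\nu_2}=1-\nu_2.
\]
Hence $0\leq\nu_2<6-\mu_2<1$. This gives $\cos\pi\nu_2>\cos\pi\mu_2>-1$, so $a$ is again non-resonant.

{\bf Step 2.} Let $N\geq4$, and fix the ordering $a_1<\cdots<a_N$. The Jacobian of (\ref{cc}) is $-(1+2\mathsf A)$, which is invertible, so $a$ depends analytically on the masses. Let $\gamma_i$ run over the numbers (\ref{nonres}), and put
\[
\mathcal D=\prod_i(1+\gamma_i)\prod_{i\neq j}(\gamma_i-\gamma_j).
\]
This is an entire symmetric function of $\kappa_2,\ldots,\kappa_{N-1}$, so it is a real-analytic function of the masses. We must show that it is not identically zero.

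For the configuration of the first $s$ bodies, let $y_s>a_s$ be the unique solution of $y=\sum_{j\leq s}m_j(y-a_j)^{-2}$, and put
\[
b_s=\sum_{j\leq s}m_j(y_s-a_j)^{-3}.
\]
Then $b_1=1$. Now add a body on the right and let $m_{s+1}\to0$. The Jacobian of (\ref{cc}) is still invertible at $m_{s+1}=0$. By the implicit function theorem and Moulton's uniqueness, the configuration of $s+1$ bodies tends to $(a_1,\ldots,a_s,y_s)$. The matrix $\mathsf A$ becomes block triangular, so its spectrum tends to the old spectrum together with $b_s$.

We also claim that $b_{s+1}\to1+3b_s$. In the configuration of $s+1$ bodies, put
\[
\Psi(y)=y-\sum_{j\leq s}m_j(y-a_j)^{-2},\qquad\delta=y_{s+1}-a_{s+1}.
\]
Then $\Psi(a_{s+1})=0$, $\Psi(y_{s+1})=m_{s+1}\delta^{-2}$, and $\Psi'\geq1$ between these points. Hence $\delta^3\leq m_{s+1}\to0$. By the mean value theorem, $m_{s+1}\delta^{-3}\to1+2b_s$. Adding the contribution $b_s$ of the first $s$ bodies proves the claim.

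Now let $m_N,m_{N-1},\ldots,m_2$ tend to zero, one after another. The eigenvalues tend to $1,4,13,\ldots$, that is, to $\kappa_k=(3^k-1)/2$. For these values,
\[
\mu_k^2=1+8\cdot3^k,\qquad\nu_k^2=13-4\cdot3^k.
\]
For $k\geq2$, the numbers $\cos\pi\nu_k=\cosh\pi|\nu_k|$ are distinct and greater than $1$.

Moreover, $\mu_k$ is irrational for $k\geq2$. Indeed, $\mu_k=2j+1$ would give $j(j+1)=2\cdot3^k$, which forces $k\leq1$. If $\mu_k\pm\mu_l$ were an integer for some $k\neq l$, then $\mu_k$ would be rational, because $\mu_k^2-\mu_l^2$ is a nonzero integer. So the numbers $\cos\pi\mu_k$ are distinct and lie in $(-1,1)$.

Thus the iterated limit of $\mathcal D$ is nonzero, and $\mathcal D\not\equiv0$.\eop

\end{document}
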